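\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PPP}{\mathfrak{P}}
\newcommand{\QQQ}{\mathfrak{Q}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Stab}{Stab}
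\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stability conditions on products with abelian varieties]{The Space of Stability Conditions on Products with Abelian Varieties, and on Calabi--Yau Threefolds with Infinite Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective variety and $A$ a polarized abelian variety of dimension $g$. We show that the entire space of stability conditions on $X\times A$ is the space of polynomial discs of degree at most $g$ in the space of stability conditions on $X$, and we find the optimal constant in the support property. This yields an explicit connected component of the full stability manifold of every Calabi--Yau threefold with infinite fundamental group. There are three main steps:

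1. We prove a maximum principle for holomorphic families of stability conditions, and use it to polarize discs.

2. When $A$ is an elliptic curve, we identify the space with the unit ball bundle of Bridgeland's norm.

3. We transfer the result from powers of an elliptic curve to arbitrary $A$, and rule out further components by restricting to the diagonal of $A\times A$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper expresses the space of Bridgeland stability conditions on a product $X\times A$, where $(A,H)$ is a polarized abelian variety, in terms of the space of stability conditions on $X$. The variety $X$ and the dimension of $A$ are arbitrary.

Our starting point is a theorem of Bayer, Macr\`i and Stellari \cite[Theorem 1.4]{BMS}. For an abelian threefold, and for the Calabi--Yau threefolds obtained from it by finite quotients, they found a four-dimensional component $\widetilde\PPP$ of the space of stability conditions whose central charge depends only on the degrees $H^{3-i}\ch_i$. It is the universal cover of the space of cubic polynomials with all roots in the upper half-plane. A point of $\widetilde\PPP$ is thus a cubic polynomial together with a logarithm on a closed disc in $\bP^1(\CC)$. The space of stability conditions on a point is $\CC$, with the exponential as central charge. Hence $\widetilde\PPP$ is a space of \emph{discs of stability conditions on a point}. We show that the point can be replaced by any variety.

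\subsection*{The space of stability conditions}
Let $X$ be a smooth complex projective variety. Fix a quotient $v\colon K_{\mathrm{num}}(X)_\Q\to\Lambda$, and let $\Stab_\Lambda(X)$ be the space of stability conditions with the support property with respect to $\Lambda$. Let $\Delta\subset\CC$ be the closed unit disc. We write $\Disc_d(X)$ for the space of continuous maps
\[
\sigma\colon\Delta\to\Stab_\Lambda(X)
\]
such that the central charge of $\sigma(\zeta)$ is a polynomial in $\zeta$ of degree at most $d$.

Let $g=\dim A\ge1$, and let $\Lambda_H\subset H^*(A,\Q)$ be spanned by the powers of $H$. We write $\Stab_{\Lambda,H}(X\times A)$ for the space of stability conditions with respect to $\Lambda\otimes\Lambda_H$. A central charge $Z$ on this lattice is the same as a polynomial
\begin{equation}\label{eq:PZ}
P_Z(t)=\frac{g!}{H^g}\,Z\bigl(-\otimes e^{tH}\bigr)\in\Hom(\Lambda,\CC)[t]
\end{equation}
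of degree at most $g$. The coordinate $\zeta=\frac{t+i}{t-i}$ identifies $\{\Im t\le0\}\cup\{\infty\}$ with $\Delta$.

\begin{Thm}\label{thm:main}
There is an isomorphism of complex manifolds
\[
\Stab_{\Lambda,H}(X\times A)\cong\Disc_g(X).
\]
It sends $\tau=(Z,\PP)$ to the unique disc with central charge $P_Z(t)/(t-i)^g$ whose value at $t=\infty$ is the restriction of $\tau$ to a fiber $X\times\{a\}$.
\end{Thm}

The theorem describes the whole space, with all its components. If $X$ is a point and $g=3$, it gives back $\widetilde\PPP$, together with the connectedness proved in \cite{FLZ}. If $X$ is a point and $g$ is arbitrary, it agrees with the prediction for abelian varieties in \cite[Conjecture 1.7]{BMS}. Since $X$ is arbitrary, the theorem can be iterated: several abelian factors lead to polydiscs.

\subsection*{Support property}
For a stability condition $\sigma=(Z,\PP)$ and a linear form $W$, Bridgeland's norm
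\[
\norm{W}_\sigma=\sup\bigl\{\abs{W(F)}/\abs{Z(F)}\;:\;F\text{ is $\sigma$-semistable}\bigr\}
\]
is the best constant in the corresponding inequality for the classes of semistable objects. We compute it exactly.

\begin{Thm}\label{thm:norm}
Let $\tau\in\Stab_{\Lambda,H}(X\times A)$ correspond to the disc $\sigma$. For a linear form $W$ on $\Lambda\otimes\Lambda_H$, put $W_\zeta=P_W(t)/(t-i)^g$. Then
\[
\norm{W}_\tau=\sup_{\abs\zeta=1}\norm{W_\zeta}_{\sigma(\zeta)}.
\]
\end{Thm}

This takes the place of the Bogomolov--Gieseker type inequalities of \cite[Theorem 8.7]{BMS}. The same norm makes Theorem \ref{thm:main} very concrete for $g=1$.

\begin{Cor}\label{cor:ball}
Let $E$ be an elliptic curve. Then $\Stab_{\Lambda,H}(X\times E)$ is the open unit ball bundle $\{(\sigma,W):\norm W_\sigma<1\}$ in the tangent bundle of $\Stab_\Lambda(X)$.
\end{Cor}

\subsection*{Calabi--Yau threefolds}
By a Calabi--Yau threefold we mean a smooth projective threefold $Y$ with $K_Y=0$ and $H^1(\OO_Y)=0$. If $\pi_1(Y)$ is infinite, then $Y$ is a free quotient either of an abelian threefold (\emph{abelian type}) or of a product $S\times E$ of a K3 surface and an elliptic curve (\emph{type K}); see \cite{Bea,OS}. Only the first kind is treated in \cite{BMS}, and only for a lattice of rank four. We treat both kinds, for the full numerical Grothendieck group.

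Let $\PPP_{d_1,\dots,d_r}$ be the space of complex polynomials of multidegree at most $(d_1,\dots,d_r)$ with no zero on $\Delta^r$. For a projective K3 surface $S$ with algebraic Mukai lattice $N(S)$, put
\[
\Sigma=\{w\in N(S)_\R\setminus\{0\}:w^2\ge0\}\cup\{w\in N(S):w^2=-2\}.
\]
Let $\QQQ(S)$ be Bridgeland's period domain, called $\mathcal P_0^+(S)$ in \cite{Bri08}. It is the component of $\{\Omega\in N(S)_\CC:(\Omega,w)\ne0\text{ for all }w\in\Sigma\}$ that contains $e^{i\omega}$ for $\omega$ ample with $\omega^2>2$. For a finite group $\Gamma$ acting on $S$, define
\[
\PPP(S,\Gamma)=\bigl\{(\Omega_0,\Omega_1)\in(N(S)^\Gamma_\CC)^2\;:\;\Omega_0\in\QQQ(S),\ \abs{(\Omega_1,w)}<\abs{(\Omega_0,w)}\text{ for all }w\in\Sigma\bigr\}.
\]

\begin{Thm}\label{thm:CY}
Write $\Stab(Y)$ for the space of stability conditions with the support property with respect to $K_{\mathrm{num}}(Y)$.
\begin{enumerate}[label=\textup{(\alph*)}]
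\item If $Y$ is a Calabi--Yau threefold of abelian type, then the universal cover of $\PPP_{1,1,1}$ (for Picard rank $3$) or of $\PPP_{1,2}$ (for Picard rank $2$) is a connected component of $\Stab(Y)$.
\item If $Y=(S\times E)/\Gamma$ for a free action of a finite group, possibly trivial, then $\Stab(Y)$ has a connected component that is a covering space of $\PPP(S,\Gamma)$.
\item Let a finite group $\Gamma$ act faithfully on $S\times E$, preserving the volume form, and let $Y$ be the crepant resolution of the quotient given by \cite{BKR}. Then the conclusion of \textup{(b)} holds for stability conditions on $Y$ with respect to $N(S)^\Gamma_\Q\otimes\Lambda_H$.
\end{enumerate}
\end{Thm}

Part (c) applies to all Borcea--Voisin threefolds. For one of the Kummer threefolds considered in \cite{BMS}, it gives a component of dimension $40$ in place of $4$; see Example \ref{ex:Kummer}.

\subsection*{Approach}
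\subsubsection*{Discs}
The semistable objects change along a disc, but the supremum of $\abs{W/Z}$ over them still obeys a maximum principle. This is enough to carry over two classical facts on polynomials without zeros in a disc: Laguerre's theorem on polar derivatives, and the Grace--Walsh--Szeg\H{o} theorem (see \cite{RS}).

\subsubsection*{Elliptic curves}
Liu's product stability conditions \cite{Liu} correspond to constant discs. Varying the stability condition on $X$ bounds Bridgeland's norm in half of the tangent directions. The other half are their complex conjugates, and the norm is invariant under conjugation.

\subsubsection*{Abelian varieties}
A polarized disc gives a symmetric stability condition on $X\times E^g$. Following Li \cite{Li26}, we descend it to projective space and restrict it to $A$. Isogenies make the resulting error in the central charge small, so that it can be corrected in advance. To see that no other stability condition $\tau$ exists, we take products of $\tau$ with a second copy of $A$ and restrict them to the diagonal. This squeezes $\tau$ between two of the stability conditions already constructed.

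\subsection*{Open questions}
In the direction of $A$ we only use the lattice $\Lambda_H$, or tensor products of such lattices. In particular, we do not settle Kontsevich's conjecture on the full stability manifold of $E^n$; see \cite{Hai,HS}. In Theorem \ref{thm:CY}(c), the classes coming from the fixed loci of $\Gamma$ are missing from the lattice. Finally, Theorem \ref{thm:main} shows that $\Stab(S\times E)$ is connected if and only if $\Stab(S)$ is, but it does not decide the latter question.

\subsection*{Related work}
For abelian threefolds, the space $\widetilde\PPP$ was shown to be all of $\Stab_H$ by Fu, Li and Zhao \cite{FLZ}, and Haiden and Sung \cite{HS} treated the full lattice on the cube of a generic elliptic curve. Li \cite{Li25} formulated a conjectural description in any dimension in terms of interlacing polynomials.

Stability conditions on the product of a variety and a curve were constructed by Liu \cite{Liu}. Continuous families are lifted to such products in \cite[Section 5]{Hyp}, which is close to our Proposition \ref{prop:product}. Restriction to fibers over an abelian variety, and uniqueness over a curve, are due to Li, Macr\`i, Perry, Stellari and Zhao \cite{LMPSZ}; see also \cite[Section 5.3]{OY}. Our uniqueness proof in the tame case follows the idea of restricting to hyperplane sections in \cite[Section 1.3]{Li25}. The descent and restriction in Section \ref{sec:construction} are those of \cite{Li26}, developed further in \cite{Fam}, with a factor $X$ carried along. Lemma \ref{lem:BM} is an instance of the Positivity Lemma of \cite{BM1}. Dutta and Vilches \cite{DV} describe the stability manifolds of ruled surfaces over curves of positive genus, and Dutta \cite{Dut} studies stability conditions on threefolds of type K.

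\subsection*{Plan of the paper}
Section \ref{sec:review} collects the results we quote, and Section \ref{sec:discs} treats discs. In Section \ref{sec:fibers} we attach a disc to every stability condition on $X\times A$. Section \ref{sec:elliptic} proves Theorem \ref{thm:main} for elliptic curves, and Sections \ref{sec:construction} and \ref{sec:space} prove Theorems \ref{thm:main} and \ref{thm:norm} in general. Section \ref{sec:CY} proves Theorem \ref{thm:CY}.

\section{Review: deforming and inducing stability conditions}\label{sec:review}

Varieties are smooth and projective over $\CC$, and functors are derived. We put $\Lambda^\vee=\Hom(\Lambda,\CC)$, and call a stability condition \emph{numerical} if it belongs to $\Stab_\Lambda(X)$ for some quotient $\Lambda$ of $K_{\mathrm{num}}(X)_\Q$. A \emph{support constant} for $\sigma=(Z,\PP)$ is a number $C$ with $\norm{v(F)}\le C\abs{Z(F)}$ for all semistable $F$. We write $m_\sigma(F)$ for the mass, and $d(\sigma,\sigma')$ for the distance of the slicings. Thus $d(\sigma,\sigma')\le\epsilon$ if and only if $\PP(\phi)\subset\PP'[\phi-\epsilon,\phi+\epsilon]$ for all $\phi$ \cite[Lemma 6.1]{Bri07}. The complex conjugate of a linear form satisfies $\norm{\overline W}_\sigma=\norm W_\sigma$.

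We will use the following results.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The map $\Stab_\Lambda(X)\to\Lambda^\vee$ is a local homeomorphism from a Hausdorff space. Support constants can be chosen uniformly on compact sets. A stability condition with support constant $C$ deforms over a ball in $\Lambda^\vee$ whose radius depends only on $C$ (\cite{Bri07}, \cite[Theorem A.10]{BMS}).

In particular, a lift of a connected family of central charges is determined by one value. If every path in a continuous family of paths lifts, with continuously varying starting points, then the whole family lifts continuously.
\item\label{S2} Stability of an object is an open condition, and its mass and extremal phases are continuous \cite{Bri07,Bri08}. Mass is subadditive in exact triangles \cite[Proposition 3.3]{Ike}.
\item\label{S3} Two stability conditions with the same central charge and $d(\sigma,\sigma')\le1$ are equal (\cite[Section 2.2]{LMPSZ}; see also \cite[Lemma 4.7]{FLZ}).
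\item\label{S4} A numerical stability condition on $X\times A$ is invariant under translations of $A$ and under tensoring with $\operatorname{Pic}^0(A)$ \cite[Theorem 3.5.1]{Pol}.
\item\label{S5} Let $f\colon Y\to Y'$ be finite. If $(Z,\PP)$ is a stability condition on $Y'$ with $f_*\OO_Y\otimes\PP(\phi)\subset\PP(\ge\phi)$ for all $\phi$, then $Z\circ f_*$ and the categories $\{F:f_*F\in\PP(\phi)\}$ form a stability condition on $Y$ \cite[Corollary 2.2.2]{Pol}.

If $f$ is surjective and $(Z,\PP)$ is a stability condition on $Y$ with $f^*f_*\PP(\phi)\subset\PP(\le\phi)$ for all $\phi$, then $Z\circ f^*$ and the categories $\{F:f^*F\in\PP(\phi)\}$ form a stability condition on $Y'$ \cite[Proposition 3.4]{Li26}.
\end{enumerate}

In \ref{S5}, the functor $f_*$, respectively $f^*$, preserves Harder--Narasimhan filtrations. So inducing does not increase the distance $d$, and the support property holds with respect to $v\circ f_*$, respectively $v\circ f^*$.

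\begin{Lem}\label{lem:linear}
Let $\sigma=(Z,\PP)\in\Stab_\Lambda(X)$, and let $W\in\Lambda^\vee$ satisfy $\norm W_\sigma<1$. Then the family $Z+\zeta W$, $\zeta\in\Delta$, has a lift with value $\sigma$ at $0$.
\end{Lem}

\begin{proof}
For small $\delta>0$, the quadratic form $\abs Z^2-\abs W^2-\delta\norm{\cdot}^2$ is non-negative on $\sigma$-semistable objects. It is negative definite on the kernel of $Z+\zeta W$ for all $\zeta\in\Delta$. By \cite[Proposition A.5]{BMS}, a neighborhood of $\sigma$ is a covering space of the connected set of central charges around $Z$ with this last property.
\end{proof}

\begin{Lem}\label{lem:mass}
Let $Z_y\in\Lambda^\vee$, $0\le y\le y_1$, be a smooth path, let $\sigma_0$ have central charge $Z_0$, and let $c\ge0$. Assume that, as far as the path lifts to stability conditions $\sigma_y$, every $\sigma_y$-semistable $F$ satisfies $\Re\bigl(\dot Z_y(F)/Z_y(F)\bigr)\ge-c$. Then the whole path lifts, and $e^{cy}m_{\sigma_y}(F)$ is non-decreasing for every object $F$.
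\end{Lem}

\begin{proof}
Let $y>0$ be a point up to which the lift exists, and let $F_j$ be the $\sigma_y$-stable factors of $F$. By \ref{S2}, for small $h>0$ we have
\[
m_{\sigma_{y-h}}(F)\le\sum_j\abs{Z_{y-h}(F_j)}\le(1+ch)\,m_{\sigma_y}(F)+o(h).
\]
So the continuous function $e^{cy}m_{\sigma_y}(F)$ has non-negative lower left derivative, and is non-decreasing. If $C$ is a support constant for $\sigma_0$, then $\norm{v(F)}\le Cm_{\sigma_0}(F)\le Ce^{cy_1}m_{\sigma_y}(F)$. Hence all $\sigma_y$ have a common support constant, and the lift continues up to $y_1$ by \ref{S1}.
\end{proof}

\section{Discs of stability conditions}\label{sec:discs}

We define $\Disc_{d_1,\dots,d_r}(X)$ like $\Disc_d(X)$, using maps from $\Delta^r$ whose central charge has multidegree at most $(d_1,\dots,d_r)$. These spaces carry the topology of uniform convergence. By \ref{S1} and compactness, they are locally homeomorphic to the corresponding spaces of polynomials, and every disc extends to a slightly larger one. We write $Z_\zeta$ for the central charge of $\sigma(\zeta)$, and $Z'_\zeta$ for its derivative.

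\subsection*{The maximum principle}

\begin{Lem}\label{lem:max}
Let $\sigma\in\Disc_d(X)$, and let $W_\zeta\in\Lambda^\vee[\zeta]$. The functions
\[
\zeta\mapsto\norm{W_\zeta}_{\sigma(\zeta)}\qquad\text{and}\qquad\zeta\mapsto\sup\Bigl\{\Re\frac{W_\zeta(F)}{Z_\zeta(F)}:F\text{ is $\sigma(\zeta)$-semistable}\Bigr\}
\]
are bounded on $\Delta$ by their suprema on the unit circle.
\end{Lem}

\begin{proof}
Fix $\epsilon>0$. On pairs $(\zeta,F)$ with $F$ a $\sigma(\zeta)$-semistable object, consider
\[
\psi(\zeta,F)=\abs{W_\zeta(F)}\big/\abs{Z_\zeta(F)}^{1+\epsilon}.
\]
A uniform support constant gives $\abs{Z_\zeta(F)}\ge m_0>0$ and $\psi\le C\abs{Z_\zeta(F)}^{-\epsilon}$. Let $M$ be the supremum of $\psi$; we may assume $M>0$.

Let $(\zeta_j,F_j)$ be a sequence with $\psi\to M$ and $\zeta_j\to\zeta$. The masses of the $F_j$ are bounded, so we may assume that their classes agree. For each $j$, the $\sigma(\zeta)$-Harder--Narasimhan factors of $F_j$ have phases in an interval whose length tends to zero. Hence these factors have bounded mass, and their classes lie in a finite set. Their phases therefore take finitely many values modulo $2$, and $F_j$ is $\sigma(\zeta)$-semistable for $j\gg0$. It follows that the set $T\subset\Delta$ of points where $M$ is attained is non-empty and closed.

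If $\psi(\zeta,F)=M$, then $F$ is stable. Otherwise its Jordan--H\"older factors $F_j$ would give
\[
\abs{W_\zeta(F)}\le M\sum_j\abs{Z_\zeta(F_j)}^{1+\epsilon}<M\abs{Z_\zeta(F)}^{1+\epsilon}.
\]
So $F$ is stable near $\zeta$. If $\zeta$ is an interior point, then $\psi(-,F)$ is the modulus of a holomorphic function near $\zeta$ and has a local maximum there, so it is constant near $\zeta$. Thus $T$ is open in the interior of $\Delta$, and it must meet the unit circle. We obtain $M\le m_0^{-\epsilon}\sup_{\abs\zeta=1}\norm{W_\zeta}_{\sigma(\zeta)}$. Letting $\epsilon\to0$ for each fixed pair $(\zeta,F)$ proves the first claim.

For the second, apply the first to $Z_\zeta+\epsilon W_\zeta$, and use that $\abs{1+\epsilon w}=1+\epsilon\Re w+O(\epsilon^2)$ uniformly for bounded $w$.
\end{proof}

\begin{Prop}\label{prop:Laguerre}
If $\sigma\in\Disc_d(X)$ with $d\ge1$, then $\norm{Z'_0}_{\sigma(0)}<d$.
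\end{Prop}

\begin{proof}
It is enough to prove the weak inequality, since we can apply it to $\sigma(R\zeta)$ for some $R>1$.

The polynomial $Z^*_\zeta=\zeta^d\,\overline{Z_{1/\bar\zeta}}$ equals $\zeta^d\overline{Z_\zeta}$ on the unit circle, so it has norm one there. By Lemma \ref{lem:max}, $\norm{Z^*_\zeta}_{\sigma(\zeta)}\le1$ on $\Delta$. Let $\abs\zeta=1$, and let $F$ be $\sigma(\zeta)$-stable. For $r\le1$ close to $1$ it is $\sigma(r\zeta)$-stable, and so
\[
r^d\,\abs{Z_{\zeta/r}(F)}\le\abs{Z_{r\zeta}(F)},
\]
with equality at $r=1$. Differentiating at $r=1$ shows that $h=\zeta Z'_\zeta(F)/Z_\zeta(F)$ satisfies $\Re h\le d/2$. For semistable $F$, the number $h$ is a convex combination of the numbers attached to its stable factors, so the same bound holds.

Given $\abs a=1$, put $W_\zeta=(a+2\zeta+\bar a\zeta^2)Z'_\zeta-d\bar a\zeta Z_\zeta$. On the unit circle,
\[
\Re\frac{W_\zeta(F)}{Z_\zeta(F)}=\bigl(2+2\Re(\bar a\zeta)\bigr)\Re h-d\Re(\bar a\zeta)\le d.
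\]
Lemma \ref{lem:max} now gives $\Re\bigl(aZ'_0(F)/Z_0(F)\bigr)\le d$ for all $\sigma(0)$-semistable $F$, and $a$ was arbitrary.
\end{proof}

Together with Lemma \ref{lem:linear}, this determines all discs of degree one.

\begin{Cor}\label{cor:linear}
The map $\sigma\mapsto(\sigma(0),Z'_0)$ identifies $\Disc_1(X)$ with $\{(\sigma,W):\norm W_\sigma<1\}$.
\end{Cor}

\subsection*{Polarization}
The \emph{polarization} of a polynomial $Z_\zeta$ of degree at most $d$ is the unique symmetric polynomial $Z(\zeta_1,\dots,\zeta_d)$, of degree at most one in each variable, with $Z(\zeta,\dots,\zeta)=Z_\zeta$.

\begin{Prop}\label{prop:GWS}
For $\sigma\in\Disc_d(X)$, the polarization of its central charge has a lift over $\Delta^d$ that agrees with $\sigma$ on the diagonal.
\end{Prop}

\begin{proof}
We first show that for $c\in\Delta$, the family $\eta\mapsto Z(\eta,c,\dots,c)$ lifts over $\Delta$, with value $\sigma(c)$ at $\eta=c$. Replacing $\sigma$ by $\sigma(R\zeta)$, we may assume $\abs c<1$. Let $\mu(\zeta)=\frac{\zeta+c}{1+\bar c\zeta}$, and put
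\[
Z^\mu(\zeta_1,\dots,\zeta_d)=\prod_j(1+\bar c\zeta_j)\cdot Z(\mu(\zeta_1),\dots,\mu(\zeta_d)).
\]
This is the polarization of $Z^\mu_\zeta=(1+\bar c\zeta)^dZ_{\mu(\zeta)}$. Rescaling $\sigma\circ\mu$ by the action of $\CC$ gives a lift of $Z^\mu_\zeta$ with value $\sigma(c)$ at $0$. By Proposition \ref{prop:Laguerre} and Lemma \ref{lem:linear}, the family
\[
Z^\mu_0+\frac\eta d\,(Z^\mu)'_0=Z^\mu(\eta,0,\dots,0)=(1+\bar c\eta)\,Z(\mu(\eta),c,\dots,c)
\]
lifts over $\Delta$. This proves the claim.

By \ref{S1}, these lifts form a continuous map on $\Delta^2$. For fixed $\eta$, it is a disc of degree at most $d-1$ in $c$, whose polarization is $Z(\eta,\zeta_2,\dots,\zeta_d)$. We conclude by induction on $d$, using \ref{S1} again for continuity in $\eta$.
\end{proof}

\subsection*{The half-plane coordinate}
Since $\frac1{t-i}=\frac{\zeta-1}{2i}$, the polynomials of degree at most $d$ in $\zeta$ are exactly the functions $P(t)/(t-i)^d$ with $\deg P\le d$. We call a pair $(P,\sigma)$ \emph{admissible} if this function lifts over $\Delta$ with value $\sigma$ at $t=\infty$. Thus $\Disc_d(X)$ is the space of admissible pairs, and the central charge of $\sigma$ is the coefficient of $t^d$ in $P$.

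By the action of $\CC$, the denominator may be replaced by $(t-w)^d$ for any $w$ with $\Im w>0$. Hence admissibility is preserved by $P(t)\mapsto c^dP(t/c)$ for $c>0$. In this coordinate the polarization is $P(t_1,\dots,t_d)/\prod_j(t_j-i)$, with the polarization of $P$ in the numerator.

\section{Restriction to the fibers}\label{sec:fibers}

Let $L$ be an ample line bundle of class $H$ on $A$, and let $p\colon X\times A\to X$ be the projection. We omit pull-backs from $A$ in the notation. The intersection pairing on $\Lambda_H$ is perfect, and we define $v\colon K(X\times A)\to\Lambda\otimes\Lambda_H$ by
\[
\int_Av(F)\,e^{kH}=v\bigl(p_*(F\otimes L^k)\bigr)\qquad\text{for all }k\in\Z.
\]
We refer to \eqref{eq:PZ} as the \emph{polynomial} of a stability condition.

\subsection*{Families of semistable objects}

\begin{Lem}\label{lem:family}
Let $Y$ and $B$ be varieties.
\begin{enumerate}[label=\textup{(\alph*)}]
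\item If $\FF,\FF'\in\Db(Y\times B)$ satisfy $\Hom^{\le0}(\FF_b,\FF'_b)=0$ for all $b\in B$, then $\Hom(\FF,\FF')=0$.
\item If $\PP$ is a slicing on $\Db(Y)$ and $\FF_b\in\PP(\phi)$ for all $b$, then $\mathrm{pr}_{Y*}\FF\in\PP[\phi-\dim B,\phi]$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (a), all derived fibers of the perfect complex $\mathrm{pr}_{B*}\mathcal{H}om(\FF,\FF')$ lie in positive degrees. So the complex itself does, and its $H^0$ vanishes. For (b), apply (a) to $\Hom(\mathrm{pr}_Y^*G,\FF)$ with $G\in\PP(>\phi)$, and to
\[
\Hom(\mathrm{pr}_{Y*}\FF,G)=\Hom(\FF,G\boxtimes\omega_B[\dim B])
\]
with $G\in\PP(<\phi-\dim B)$.
\end{proof}

\begin{Cor}\label{cor:restrict}
Let $\tau=(Z,\PP)$ be a numerical stability condition on $X\times A$, and let $F\in\PP(\phi)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $F\otimes L^{-1}\in\PP(\le\phi)$ and $F\otimes L\in\PP(\ge\phi)$.
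\item The categories $\PP_X(\phi)=\{G:G\boxtimes\OO_a\in\PP(\phi)\}$ do not depend on $a\in A$, and define a stability condition $\tau|_X$ on $X$. Moreover, $F|_{X\times\{a\}}\in\PP_X[\phi,\phi+g]$.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $\mathcal U$ be the Poincar\'e bundle and $V$ a vector bundle on $\widehat A$. By \ref{S4}, Lemma \ref{lem:family} applies to the family $F\otimes\mathcal U\otimes V$ over $\widehat A$. So the tensor product of $F$ with the Fourier--Mukai transform of $V$ lies in $\PP[\phi-g,\phi]$. Both $L^{-1}$ and $\OO_a[-g]$ are transforms of vector bundles \cite{Muk}. The first case gives (a), the claim for $L$ following by adjunction. The second case gives (b), by \ref{S5} and \ref{S4}.
\end{proof}

We call $\tau|_X$ the \emph{restriction} of $\tau$. It defines a continuous map $\Stab_{\Lambda,H}(X\times A)\to\Stab_\Lambda(X)$.

\subsection*{Isogenies}
Let $\underline m$ denote multiplication by $m\ge1$ on the factor $A$. The bundle $\underline m_*\OO$ is a sum of line bundles in $\operatorname{Pic}^0(A)$, and $\underline m^*\underline m_*F$ is a sum of translates of $F$. By \ref{S4} and \ref{S5}, a numerical stability condition $\tau$ therefore induces stability conditions
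\[
\tau_{[m]}=\bigl(Z\circ\underline m_*,\ \{F:\underline m_*F\in\PP(\phi)\}\bigr),\qquad
\tau_{[1/m]}=\bigl(m^{-2g}Z\circ\underline m^*,\ \{F:\underline m^*F\in\PP(\phi)\}\bigr),
\]
and the two operations are mutually inverse. We write $\tau\otimes L$ for the stability condition with central charge $Z(-\otimes L)$ and slices $\{F:F\otimes L\in\PP(\phi)\}$. All three operations preserve the distance $d$, the restriction to $X$, and the space $\Stab_{\Lambda,H}(X\times A)$. If $\tau$ has polynomial $P(t)$, then $\tau_{[m]}$ and $\tau\otimes L$ have polynomials $m^{2g}P(t/m^2)$ and $P(t+1)$. By \ref{S4} we also have $(\tau\otimes L)_{[m]}=\tau_{[m]}\otimes L^{m^2}$.

\subsection*{The disc of a stability condition}
Define an operator $f$ on $\Lambda_H$ by
\[
f(e^{tH})=(gt-t^2H)\,e^{tH},\qquad\text{that is,}\qquad f\Bigl(\frac{H^k}{k!}\Bigr)=(g-k+1)\frac{H^{k-1}}{(k-1)!},\quad f(1)=0.
\]
It is self-adjoint, because $\int_Af(e^{tH})e^{uH}$ is a constant multiple of $tu(t+u)^{g-1}$. For $s\in\R$ put $f_s=e^{sH}fe^{-sH}$.

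\begin{Lem}\label{lem:BM}
Let $\tau$ be a numerical stability condition on $X\times A$ whose central charge $Z$ factors through $\Lambda\otimes\Lambda_H$. Then every $\tau$-semistable $F$ satisfies
\[
\Im\frac{Z(f_sv(F))}{Z(F)}\le0\qquad\text{for all }s\in\R.
\]
\end{Lem}

\begin{proof}
Let $C\subset A$ be a smooth curve whose class is a multiple of $H^{g-1}$, and put $\kappa=H\cdot C/g$. The convolution $F*\OO_C$ is the push-forward of a family of translates of $F$ over $C$. By Lemma \ref{lem:family}, $\Im\bigl(Z(F*\OO_C)/Z(F)\bigr)\le0$.

We compute its class. The pull-back of $H$ under the addition map is $H_1+H_2+\Pi$ with $\Pi\in H^1(A)\otimes H^1(A)$. In a symplectic basis for $H$ one finds $\int_C\Pi^2=-2\kappa H$. Hence the push-forward of $e^{t(H_1+H_2+\Pi)}\,\mathrm{pr}_2^*\ch(\OO_C)$ to the first factor is $\bigl(\chi(\OO_C)+\kappa(gt-t^2H)\bigr)e^{tH}$. Since $f$ is self-adjoint, this gives
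\[
v(F*\OO_C)=\bigl(\chi(\OO_C)+\kappa f\bigr)v(F),
\]
and the case $s=0$ follows.

Now apply this case to $\underline m^*F\otimes L^{-j}$, which is semistable for $\tau_{[m]}\otimes L^j$. On $\Lambda_H$ we have $\underline m_*e^{jH}fe^{-jH}\underline m^*=m^{2g+2}f_{j/m^2}$. This proves the inequality for all rational $s$, and hence for all real $s$.
\end{proof}

\begin{Prop}\label{prop:necessary}
If $\tau\in\Stab_{\Lambda,H}(X\times A)$ has polynomial $P$, then $(P,\tau|_X)$ is admissible.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:BM}, the path $y\mapsto Z\circ\exp(iyf_s)$, $y\ge0$, satisfies the hypothesis of Lemma \ref{lem:mass} with $c=0$. We obtain a continuous family $\tau_{s,y}$ for $s\in\R$ and $y\ge0$, with $\tau_{s,0}=\tau$.

We have $\exp(uf_s)(H^g/g!)=u^ge^{(s+1/u)H}$. So for $y>0$, the restriction of $\tau_{s,y}$ has central charge $P(t)/(t-s)^g$, where $t=s-i/y$. We rescale it by
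\[
\Bigl(\frac{t-s}{t-i}\Bigr)^g=(1+y+iys)^{-g},
\]
using the principal logarithm of $1+y+iys$. The result is a lift of $Z_\zeta=P(t)/(t-i)^g$ over the open unit disc, which tends to $\tau|_X$ along a path ending at $\zeta=1$.

Choose a small round neighborhood $U\subset\CC$ of $1$ over which $Z_\zeta$ has a lift $\sigma_U$ with $\sigma_U(1)=\tau|_X$. For $R>1$ close to $1$, let $\tau'$ be the deformation of $\tau$ corresponding to $Z_{R\zeta}$. Then $\tau'|_X=\sigma_U(R)$. The previous paragraph, applied to $\tau'$, gives a lift of $Z_\zeta$ over $\{\abs\zeta<R\}$ that tends to $\sigma_U(R)$ along a path ending at $R$. It agrees with $\sigma_U$ near the end of this path, and hence on the connected set $U\cap\{\abs\zeta<R\}$. In particular, its value at $1$ is $\tau|_X$.
\end{proof}

We have thus defined a map
\begin{equation}\label{eq:D}
D\colon\Stab_{\Lambda,H}(X\times A)\to\Disc_g(X).
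\end{equation}
It is continuous because restriction is. It is linear and invertible on central charges, so it is a local biholomorphism. Theorem \ref{thm:main} asserts that $D$ is bijective.

\subsection*{Uniqueness}

\begin{Def}\label{def:tame}
A numerical stability condition $\tau$ on $X\times A$ is \emph{tame} if $d(\tau_{[m]},\tau_{[m]}\otimes L)<1$ for some $m$.
\end{Def}

This is an open condition. The slices of $(\tau_{[m]}\otimes L)_{[1/m]}$ are $\{F:F\otimes\underline m_*L\in\PP(\phi)\}$. So $\tau$ is tame if and only if there are $m$ and $\epsilon<1$ with
\begin{equation}\label{eq:tame}
\PP(\phi)\otimes\underline m_*L\subset\PP[\phi-\epsilon,\phi+\epsilon]\qquad\text{for all }\phi.
\end{equation}

\begin{Prop}\label{prop:unique}
Let $\tau,\tau'$ be numerical stability conditions on $X\times A$ with the same central charge and the same restriction. If $g=1$, or if both are tame, then $\tau=\tau'$.
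\end{Prop}

\begin{proof}
By \ref{S3} and symmetry, it is enough to prove
\begin{equation}\label{eq:vanish}
\Hom(F,F')=0\qquad\text{for }F\in\PP(\phi),\ F'\in\PP'(\phi'),\ \phi>\phi'+1.
\end{equation}
For $g=1$, this follows from Corollary \ref{cor:restrict}(b) and Lemma \ref{lem:family}(a).

Now let both be tame. If $d(\tau_{[m]},\tau_{[m]}\otimes L)<1$, then $d(\tau_{[ml]},\tau_{[ml]}\otimes L^{l^2})<1$ for all $l$. By Corollary \ref{cor:restrict}(a), the same holds for smaller positive powers of $L$. After applying a common isogeny, we may therefore assume that the very ample bundle $\OO(1)=L^3$ satisfies
\begin{equation}\label{eq:amplitude}
\PP(\phi)\otimes\OO(-1)\subset\PP[\phi-1,\phi]
\end{equation}
for all $\phi$, and likewise for $\PP'$.

For a smooth hyperplane section $B$, this gives $\PP(\phi)\otimes\OO_B\subset\PP[\phi,\phi+1]$. By \ref{S5}, $\tau$ induces a stability condition on $X\times B$. It satisfies \eqref{eq:amplitude} again, and restriction to $X\times B$ sends $\PP(\phi)$ to objects with phases in $[\phi,\phi+1]$. Iterating, $\tau$ and $\tau'$ induce stability conditions on $X\times V$ for every $V$ obtained by taking successive smooth hyperplane sections. We show by induction on $\dim V$ that they agree. For $\dim V=0$ this is the assumption $\tau|_X=\tau'|_X$.

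For the induction step we prove \eqref{eq:vanish} on $X\times V$. Let $B\subset V$ be a smooth hyperplane section, and let $j\ge0$. For the common stability condition on $X\times B$, the phases of $F|_B$ are at least $\phi$, and those of $F'(-j)|_B$ are at most $\phi'+1$. Thus $\Hom^{\le0}(F|_B,F'(-j)|_B)=0$, and the equation of $B$ induces isomorphisms
\begin{equation}\label{eq:isos}
\Hom(F,F'(-j-1))\xrightarrow{\ \sim\ }\Hom(F,F'(-j))\qquad\text{for all }j\ge0.
\end{equation}
By Serre duality and Serre vanishing, there is a coherent sheaf $\KK$ on $V$ with $\Hom(F,F'(-j))^*=H^0(V,\KK(j))$ for $j\gg0$, compatibly with multiplication by sections. Then \eqref{eq:isos} shows that $B$ is disjoint from the support of $\KK$. The smooth hyperplane sections cover $V$, so $\KK=0$. Using \eqref{eq:isos} once more, we get $\Hom(F,F')=0$.
\end{proof}

\section{Elliptic curves}\label{sec:elliptic}

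In this section $A=E$ is an elliptic curve and $L=\OO_E(0)$. We have $v(F)=a(F)\otimes1+b(F)\otimes H$, where $a(F)=v(F|_{X\times\{0\}})$ and $b(F)=v(p_*F)$. The central charge $Z\circ b-w\,Z\circ a$ has polynomial $(t-w)Z$. For $Z\in\Lambda^\vee$ we put
\[
Z^\boxtimes=Z\circ b-i\,Z\circ a.
\]
The Fourier--Mukai transform $\Phi$ in the direction of $E$ acts by $(a,b)\mapsto(b,-a)$. It satisfies $\Phi(G\boxtimes\OO_0)=G\boxtimes\OO_E$ and $\Phi(F)|_{X\times\{0\}}=p_*F$.

\begin{Thm}[{\cite[Sections 4 and 5]{Liu}; see also \cite[Theorem 4.1]{LMPSZ}}]\label{thm:Liu}
Let $\sigma=(Z,\PP_\sigma)\in\Stab_\Lambda(X)$ with $Z(\Lambda)\subset\Q+i\Q$. There is a stability condition on $X\times E$ with central charge $Z^\boxtimes$, whose heart contains $\PP_\sigma(0,1]\boxtimes\OO_0$, and which has the support property with respect to $(a,Z\circ b)$.
\end{Thm}

The condition on the heart says that the restriction is $\sigma$. We need to strengthen the support property, and to make it uniform in $\sigma$.

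\begin{Lem}\label{lem:uniform}
Let $\tau=(Z_\tau,\PP)$ be a numerical stability condition on $X\times E$, with restriction $\sigma=(Z,\PP_\sigma)\in\Stab_\Lambda(X)$ and $Z_\tau=Z\circ b-w\,Z\circ a$, where $\Im w>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $k\in\Z$ we have $\PP_\sigma(\phi)\boxtimes L^k\subset\PP(\phi+\theta)$, where $\theta=\frac1\pi\arg(k-w)\in(-1,0)$.
\item Assume that $w=i$ and that $Z\circ a$ factors through the lattice of $\tau$. Let $C$ be a support constant for $\sigma$. Then $\norm{a(F)}$ and $\norm{b(F)}$ are at most $4C\abs{Z_\tau(F)}$ for all $\tau$-semistable $F$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Apply Corollary \ref{cor:restrict}(b) to the transform of $\tau$ under the autoequivalence $\Phi(-)\otimes L^k$. It shows that the categories $\{G:G\boxtimes L^k\in\PP(\phi+\theta)\}$ form a slicing. This slicing is compatible with $Z$, since $Z_\tau(G\boxtimes L^k)=(k-w)Z(G)$. For $G\in\PP_\sigma(\phi)$, the object $G\boxtimes L^k$ is the push-forward of a family over $E$ with fibers $G\boxtimes\OO_e$. It therefore lies in $\PP[\phi-1,\phi]$. By \ref{S3}, our slicing equals $\PP_\sigma$.

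(b) Consider the path $Z_x=Z_\tau+x\,Z\circ a$ for $0\le x\le1$. Let $F$ be semistable for a numerical stability condition with central charge $Z_x$, and put $u=Z(a(F))/Z_x(F)$. We have $f_s(a,b)=(b-sa,\,s(b-sa))$. With $r=-x-s$, Lemma \ref{lem:BM} reads
\[
r^2\Im u+2r\Re u+(1-\Im u)\ge0\qquad\text{for all }r\in\R.
\]
The discriminant gives $\abs u^2\le\Im u$, and so $\abs u\le1$. Hence Lemma \ref{lem:mass} applies to our path with $c=1$.

By \ref{S3}, the restriction to $X$ is constant along the lifted path. So its endpoint is $\tau\otimes L$, by Proposition \ref{prop:unique}. Lemma \ref{lem:mass} then gives
\[
m_\tau(F\otimes L^{-1})\le e\cdot m_{\tau\otimes L}(F\otimes L^{-1})=e\cdot m_\tau(F).
\]
The cone of $F\otimes L^{-1}\to F$ is $F|_{X\times\{0\}}\boxtimes\OO_0$. Thus $m_\sigma(F|_{X\times\{0\}})\le4m_\tau(F)$, which proves the bound for $a(F)$.

We have $Z_\tau\circ\Phi=-iZ_\tau$. So the categories $\{F:\Phi(F)\in\PP(\phi-\frac12)\}$ define a numerical stability condition with central charge $Z_\tau$. Its restriction is $\sigma$ by (a), and so it equals $\tau$ by Proposition \ref{prop:unique}. Hence $\Phi$ preserves semistability, and the bound for $b(F)=a(\Phi F)$ follows.
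\end{proof}

\begin{Prop}\label{prop:product}
For every $\sigma=(Z,\PP_\sigma)\in\Stab_\Lambda(X)$ there is a unique $\sigma^\boxtimes\in\Stab_{\Lambda,H}(X\times E)$ with central charge $Z^\boxtimes$ and restriction $\sigma$. It depends continuously on $\sigma$.
\end{Prop}

\begin{proof}
Uniqueness is Proposition \ref{prop:unique}. For rational $Z$, existence follows from Theorem \ref{thm:Liu} and Lemma \ref{lem:uniform}(b). The lemma also gives a common support constant for the $(\sigma')^\boxtimes$, where $\sigma'$ ranges over the rational points near a given $\sigma$. If such a $\sigma'$, with central charge $Z'$, is close enough to $\sigma$, then by \ref{S1} we can deform $(\sigma')^\boxtimes$ along the segment from $(Z')^\boxtimes$ to $Z^\boxtimes$. The restriction of this path lifts the segment from $Z'$ to $Z$, so it ends at $\sigma$. Continuity follows from deformation and uniqueness.
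\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $(E,L)$]
The map $D$ is injective by Proposition \ref{prop:unique}. Let $\sigma(\zeta)$ be a disc with central charge $Z_0+\zeta Z_1$, and put $\tau_0=\sigma(0)^\boxtimes$. By Corollary \ref{cor:linear},
\[
\norm{\overline{Z_1}}_{\sigma(0)}=\norm{Z_1}_{\sigma(0)}<1.
\]
So $Z_0+\zeta\overline{Z_1}$ also lifts to a disc centered at $\sigma(0)$. Applying Proposition \ref{prop:product} to each of its points gives a disc in $\Stab_{\Lambda,H}(X\times E)$, centered at $\tau_0$, with central charge $Z_0^\boxtimes+\zeta\,(\overline{Z_1})^\boxtimes$. Corollary \ref{cor:linear}, now on $X\times E$, shows that $\norm{(\overline{Z_1})^\boxtimes}_{\tau_0}<1$.

The complex conjugate of $(\overline{Z_1})^\boxtimes$ is $W=Z_1\circ b+i\,Z_1\circ a$. Hence $\norm W_{\tau_0}<1$, and $Z_0^\boxtimes+\lambda W$ lifts to a family $\tau_\lambda$ for $\lambda\in\Delta$. The restriction $\tau_\lambda|_X$ has central charge $Z_0+\lambda Z_1$, so it equals $\sigma(\lambda)$. The polynomial of $\tau_1$ is $(t-i)Z_0+(t+i)Z_1$. Therefore $D(\tau_1)$ is the given disc.
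\end{proof}

Corollary \ref{cor:ball} follows from this and Corollary \ref{cor:linear}.

\begin{Rem}\label{rem:iterate}
By induction on $r$, the space of stability conditions on $X\times E^r$ with respect to $\Lambda\otimes\Lambda_H^{\otimes r}$ is $\Disc_{1,\dots,1}(X)$. In particular, such a stability condition is determined by its polynomial $Z(-\otimes e^{\sum t_jH_j})$ and its restriction to $X\times\{0\}$. Comparing with the deformations given by \ref{S1}, we see that a sequence with the same restriction as $\tau$ converges to $\tau$ as soon as the polynomials converge to that of $\tau$.
\end{Rem}

\section{Construction of stability conditions}\label{sec:construction}

Replacing $H$ by a multiple changes neither the lattice nor the notion of an admissible pair. So from now on we assume that $L$ is very ample. It defines an embedding $A\subset\bP^N$, and a general linear projection gives a finite map $A\to\bP^g$. Together they give a closed embedding
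\[
\iota\colon A\hookrightarrow\mathbf P=\bP^g\times\bP^N,\qquad\iota^*\OO(k,l)=L^{k+l}.
\]
Fix an elliptic curve $E$. The quotient of $E^n$ by $\mathsf W_n=\{\pm1\}^n\rtimes\mathfrak S_n$ is $\bP^n$. Let $\pi\colon E^g\times E^N\to\mathbf P$ be the quotient by $\mathsf W=\mathsf W_g\times\mathsf W_N$. The bundle $\pi^*\OO(k,l)$ is an exterior product, of degree $2k$ on each of the first $g$ factors and of degree $2l$ on the others.

\begin{Lem}\label{lem:descent}
A $\mathsf W$-invariant numerical stability condition on $X\times E^{g+N}$ induces, via $\pi^*$, a stability condition on $X\times\mathbf P$.
\end{Lem}

\begin{proof}
This is the argument of \cite{Li26}. By \cite[Corollary 4.2]{Li26}, the structure sheaf of $(\bP^1)^n\times_{\bP^n}(\bP^1)^n$ has a filtration whose factors are the structure sheaves of the graphs of permutations, twisted by line bundles $\OO(-k_1,\dots,-k_n)$ with all $k_j\ge0$. The fiber product $E\times_{\bP^1}E$ is the union of the graphs of $\pm1$, so its structure sheaf has a filtration of the same kind with two steps. By flat base change, $\pi^*\pi_*F$ is therefore an iterated extension of objects $w^*F\otimes M^{-1}$. Here $w\in\mathsf W$, and $M$ is an exterior product of line bundles of non-negative degree.

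If $F\in\PP(\phi)$, these objects lie in $\PP(\le\phi)$, by invariance, \ref{S4}, and Corollary \ref{cor:restrict}(a) applied to each factor $E$. So \ref{S5} applies.
\end{proof}

Fix also a truncated resolution
\[
\EE_\bullet=\bigl[\EE_J\to\dots\to\EE_1\to\EE_0=\OO_{\mathbf P}\bigr]
\]
of $\iota_*\OO_A$, with $J=\dim\mathbf P$ and each $\EE_j$ a sum of line bundles. Since $\Ext^{J+1}$ vanishes between sheaves on $\mathbf P$, the sheaf $\iota_*\OO_A$ is a direct summand of $\EE_\bullet$ in $\Db(\mathbf P)$.

\begin{Prop}\label{prop:exist}
Every admissible pair $(P,\sigma)\in\Disc_g(X)$ is the image under $D$ of a tame stability condition.
\end{Prop}

\begin{proof}
Let $T(x)=\bigl(\frac x{1-e^{-x}}\bigr)^{g+N+2}$, so that $T(H)$ is the restriction to $A$ of the Todd class of $\mathbf P$. With $\partial=d/dt$, put
\[
Q_m=e^{i\partial/2m^2}\,T(\partial/m^4)\,P.
\]
The polynomials $Q_m$ converge to $P$ and have the same coefficient of $t^g$. So $(Q_m,\sigma)$ is admissible for $m\gg0$.

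\emph{Step 1: powers of $E$.} Let $\mathbf Q_m(t_1,\dots,t_g)$ be the polarization of $2^gQ_m(t/2)$. By Proposition \ref{prop:GWS} and Remark \ref{rem:iterate}, there is a stability condition $\alpha_m$ on $X\times E^g\times E^N$ with restriction $\sigma$ and polynomial
\[
\mathbf Q_m(t_1,\dots,t_g)\prod_{j=1}^N(u_j-i).
\]
The $\alpha_m$ converge to the stability condition $\alpha_\infty$ obtained in the same way from $P$. Let $\beta_m$ be obtained from $\alpha_m$ by the operation $(-)_{[m^2]}$ in each of the first $g$ factors, and $(-)_{[m]}$ in each of the others. Its polynomial is
\begin{equation}\label{eq:beta}
m^{4g}\,\mathbf Q_m(t_1/m^4,\dots,t_g/m^4)\prod_j(u_j-im^2).
\end{equation}

For fixed $k,l$, undo the isogenies on $\beta_m\otimes\pi^*\OO(k,l)$. The result has restriction $\sigma$, and its polynomial is that of $\alpha_m$ with each $t_j$ shifted by $2k/m^4$ and each $u_j$ by $2l/m^2$. By Remark \ref{rem:iterate} it also converges to $\alpha_\infty$. Isogenies preserve distances, so
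\begin{equation}\label{eq:small}
d\bigl(\beta_m,\ \beta_m\otimes\pi^*\OO(k,l)\bigr)\to0\qquad\text{as }m\to\infty.
\end{equation}

\emph{Step 2: descent and restriction.} The group $\mathsf W$ fixes the polynomial and the restriction of $\beta_m$, so it fixes $\beta_m$. By Lemma \ref{lem:descent}, $\beta_m$ induces a stability condition $(Z_{\mathbf P},\PP_{\mathbf P})$ on $X\times\mathbf P$. Fix $m$ so large that the distance in \eqref{eq:small} is at most $\frac12$ for $\OO(1,0)$ and for all line bundles occurring in $\EE_\bullet$. Then $\PP_{\mathbf P}(\phi)\otimes\EE_j[j]\subset\PP_{\mathbf P}(\ge\phi)$ for all $j$, and hence $\PP_{\mathbf P}(\phi)\otimes\iota_*\OO_A\subset\PP_{\mathbf P}(\ge\phi)$. By \ref{S5} we obtain a stability condition $\gamma$ on $X\times A$, for which $F$ is semistable if and only if $\pi^*\iota_*F$ is $\beta_m$-semistable. It satisfies $d(\gamma,\gamma\otimes L)\le\frac12$.

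The class of $\iota_*F$ in $\Lambda\otimes K(\mathbf P)$ carries the same information as the classes $v(p_*(F\otimes L^{k+l}))$, that is, as $v(F)$. Moreover, $\pi^*$ embeds $K(\mathbf P)_\Q$ into $\Lambda_H^{\otimes(g+N)}\subset H^*(E^{g+N},\Q)$. Hence $\gamma\in\Stab_{\Lambda,H}(X\times A)$. The object $\pi^*\iota_*(G\boxtimes\OO_a)$ is an iterated extension of objects $G\boxtimes\OO_e$, so $\gamma|_X$ has the same slicing as $\sigma$.

\emph{Step 3: the central charge.} Let $h_1,h_2$ be the hyperplane classes on $\mathbf P$, and choose $q\in\Lambda^\vee[x]$ with $\int_{\bP^g}q(h_1)e^{th_1}=m^{4g}Q_m(t/m^4)$. By \eqref{eq:beta}, up to a positive constant we have
\[
Z_{\mathbf P}(-\boxtimes V)=\int_{\mathbf P}q(h_1)\,e^{-im^2h_2/2}\ch(V)\qquad\text{for }V\in\Db(\mathbf P).
\]
By Grothendieck--Riemann--Roch, the polynomial of $\gamma$ is then a positive multiple of
\begin{align*}
\frac1{H^g}\int_Aq(H)\,e^{-im^2H/2}\,T(H)^{-1}e^{tH}
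&=e^{-im^2\partial/2}\,T(\partial)^{-1}\bigl(m^{4g}Q_m(t/m^4)\bigr)\\
&=m^{4g}P(t/m^4).
\end{align*}
We rescale $\gamma$ so that the multiple is one. Then $\gamma_{[1/m^2]}$ is tame, with polynomial $P$ and restriction $\sigma$.
\end{proof}

For constant discs, the construction also controls the phases of exterior products.

\begin{Lem}\label{lem:exterior}
Let $\sigma=(Z,\PP_\sigma)\in\Stab_\Lambda(X)$. There is $\gamma=(Z_\gamma,\PP_\gamma)\in\Stab_{\Lambda,H}(X\times A)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Its restriction is $\sigma$, its polynomial is $(t-w)^gZ$ for some $w\in\CC$, and $d(\gamma,\gamma\otimes L)<1$.
\item For every $\eta>0$ there is an integer $k$ such that, for all $\phi$,
\[
\PP_\sigma(\phi)\boxtimes L^k\subset\PP_\gamma(\ge\phi-\eta),\qquad\PP_\sigma(\phi)\boxtimes L^{-k}\subset\PP_\gamma(\le\phi-g+\eta).
\]
\end{enumerate}
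\end{Lem}

\begin{proof}
Let $P=(t-i)^gZ$, and take $\gamma$ as in the previous proof. Then (a) holds with $w=im^4$.

The polynomial \eqref{eq:beta} is now $Z$ times a scalar polynomial. We claim that, for $G\in\PP_\sigma(\phi)$ and an exterior product $M$ of line bundles on $E^{g+N}$,
\begin{equation}\label{eq:phases}
G\boxtimes M\text{ is $\beta_m$-semistable of phase }\phi+\theta(M),
\end{equation}
where $\theta(M)$ does not depend on $G$, tends to $0$ when all degrees of $M$ tend to $+\infty$, and tends to $-(g+N)$ when all degrees tend to $-\infty$.

To see this, consider more generally a stability condition on $X\times E^r$ as in Remark \ref{rem:iterate}, with restriction $\sigma$ and polynomial $R(t_1,\dots,t_r)Z$ for a scalar polynomial $R$. By that remark, $R/\prod_j(t_j-i)$ has no zero on the closed polydisc, and its value at $(\infty,\dots,\infty)$ is $1$. Let $\vartheta$ be its continuous argument divided by $\pi$, normalized to vanish at that point. For integers $k_1,\dots,k_r$ and $0\le n\le r$, put
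\[
M_n=L^{k_1}\boxtimes\dots\boxtimes L^{k_n}\boxtimes\OO_0\boxtimes\dots\boxtimes\OO_0,\qquad
\theta_n=\vartheta(k_1,\dots,k_n,\infty,\dots,\infty)+\sum_{j\le n}\frac{\arg(k_j-i)}\pi,
\]
where $L=\OO_E(0)$ in this formula, and $\arg(k_j-i)\in(-\pi,0)$. We show by induction on $n$ that $G\boxtimes M_n$ is semistable of phase $\phi+\theta_n$; the case $n=0$ is the definition of restriction.

Each $L^{k_j}$ is the image of $\OO_0$ under an autoequivalence. So by Corollary \ref{cor:restrict}(b), the functor that inserts the factors of $M_n$ in all positions other than the $n$-th induces a numerical stability condition on $X\times E$. By induction, its restriction is $\sigma$, rescaled and with phases shifted by $\theta_{n-1}$. Its polynomial is a multiple of $(t-w_n)Z$, with $\Im w_n>0$ because $R/\prod_j(t_j-i)$ has no zeros. By Lemma \ref{lem:uniform}(a), $G\boxtimes M_n$ is semistable of phase $\phi+\theta_{n-1}+\frac1\pi\arg(k_n-w_n)$. This equals $\phi+\theta_n$, as one sees by following the argument of $(t-w_n)/(t-i)$ along the real line from $+\infty$ to $k_n$. Since $\vartheta$ is continuous at $(\infty,\dots,\infty)$, the claim \eqref{eq:phases} follows.

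The sheaf $\iota_*L^{2l}$ is a direct summand of $\EE_\bullet(l,l)$, which is an iterated extension of the objects $\EE_j(l,l)[j]$ with $j\ge0$. For $l\gg0$, \eqref{eq:phases} gives the first inclusion in (b), with $k=2l$. As $\omega_A$ is trivial, duality shows that $\iota_*L^{-2l}[g]$ is a direct summand of $\EE_\bullet^\vee\otimes\omega_{\mathbf P}(-l,-l)[g+N]$. This is an iterated extension of the objects $\EE_j^\vee\otimes\omega_{\mathbf P}(-l,-l)[g+N-j]$ with $j\ge0$, and \eqref{eq:phases} gives the second inclusion.
\end{proof}

\section{The space of stability conditions on \texorpdfstring{$X\times A$}{X x A}}\label{sec:space}

By Propositions \ref{prop:unique} and \ref{prop:exist}, the map $D$ of \eqref{eq:D} is a bijection from the set of tame stability conditions onto $\Disc_g(X)$. The next result therefore completes the proof of Theorem \ref{thm:main}.

\begin{Prop}\label{prop:alltame}
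Every $\tau=(Z,\PP)\in\Stab_{\Lambda,H}(X\times A)$ is tame.
\end{Prop}

\begin{proof}
Let $\tau^\dagger=(Z,\PP^\dagger)$ be the tame stability condition with $D(\tau^\dagger)=D(\tau)$. We show that $\tau=\tau^\dagger$.

Put $Y=X\times A$. Apply Lemma \ref{lem:exterior} to $\tau$, with $Y$ in place of $X$, to obtain a stability condition $\gamma$ on $Y\times A$. Fix $\eta>0$, and let $k$ be as in that lemma. With all operations taken in the last factor, define
\[
\gamma_m^\pm=(\gamma\otimes L^{\pm k})_{[1/m]}.
\]
These stability conditions are tame with respect to the last factor, and their restriction to $Y$ is $\tau$. Their polynomials are $(t-w_m^\pm)^gZ$, where $w_m^\pm=(w\mp k)/m^2\to0$. Since $\underline m^*\OO_A=\OO_A$, every $F\in\PP(\phi)$ satisfies
\begin{equation}\label{eq:sandwich}
F\boxtimes\OO_A\in\PP_{\gamma_m^+}(\ge\phi-\eta)\qquad\text{and}\qquad F\boxtimes\OO_A\in\PP_{\gamma_m^-}(\le\phi-g+\eta).
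\end{equation}

Let $\delta\colon Y\to Y\times A$ be the embedding $(x,a)\mapsto(x,a,a)$. The automorphism $(x,a,a')\mapsto(x,a,a'-a)$ takes its image to the fiber $Y\times\{0\}$. Corollary \ref{cor:restrict}(b) holds for all numerical stability conditions, so $\gamma_m^\pm$ induces via $\delta_*$ a stability condition $\tau_m^\pm$ on $Y$. We record its properties.
\begin{itemize}
\item The pairing of $v(\delta_*F)$ with $e^{lH}$ in the last factor is $e^{lH}v(F)$. Hence $\tau_m^\pm$ lies in $\Stab_{\Lambda,H}(X\times A)$, and its central charge is $Z\circ e^{-w_m^\pm H}$.
\item We have $\delta_*(G\boxtimes\OO_0)=G\boxtimes\OO_0\boxtimes\OO_0$. Hence $\tau_m^\pm|_X=\tau|_X$.
\item The projection formula gives $\delta_*(F\otimes\underline m_*L)=\delta_*F\otimes\mathrm{pr}_3^*\,\underline m_*L$. Hence \eqref{eq:tame} passes from $\gamma_m^\pm$ to $\tau_m^\pm$, which is therefore tame.
\end{itemize}
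For $m\gg0$, the small deformation of $\tau^\dagger$ with central charge $Z\circ e^{-w_m^\pm H}$ is tame as well, and its restriction is $\tau|_X$. By Proposition \ref{prop:unique} it equals $\tau_m^\pm$. Thus $\tau_m^\pm\to\tau^\dagger$ as $m\to\infty$.

Let $F\in\PP(\phi)$. We have $\delta^*(F\boxtimes\OO_A)=F$. By \eqref{eq:sandwich} and the last assertion of Corollary \ref{cor:restrict}(b), the phases of $F$ are at least $\phi-\eta$ for $\tau_m^+$, and at most $\phi+\eta$ for $\tau_m^-$. In the limit we get $F\in\PP^\dagger[\phi-\eta,\phi+\eta]$. As $\eta$ was arbitrary, $\tau=\tau^\dagger$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
By Corollary \ref{cor:linear}, $\norm W_\tau<1$ holds if and only if $Z+\lambda W$, $\lambda\in\Delta$, lifts to a disc centered at $\tau$. By Theorem \ref{thm:main}, this means that $Z_\zeta+\lambda W_\zeta$ has a lift over $\Delta^2$ that equals $\sigma(\zeta)$ for $\lambda=0$. By Corollary \ref{cor:linear} and \ref{S1}, such a lift exists if and only if $\norm{W_\zeta}_{\sigma(\zeta)}<1$ for all $\zeta\in\Delta$. Rescaling $W$, we conclude that $\norm W_\tau=\sup_{\zeta\in\Delta}\norm{W_\zeta}_{\sigma(\zeta)}$. By Lemma \ref{lem:max}, this is the supremum over the unit circle.
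\end{proof}

\section{Calabi--Yau threefolds with infinite fundamental group}\label{sec:CY}

We use the inducing theorem of \cite[Theorem 1.1]{MMS} in the following form. Let a finite group $\Gamma$ act on a variety $V$, and let $v\colon K(V)\to\Lambda$ be $\Gamma$-invariant. Then the $\Gamma$-invariant stability conditions form a union of components of $\Stab_\Lambda(V)$, and inducing identifies it with a union of components of $\Stab_\Lambda([V/\Gamma])$. This is \cite[Theorem 10.1]{BMS}, whose proof uses only that the lattice is invariant.

\subsection*{Abelian type}
Let $Y=A/\Gamma$ be of abelian type. By \cite[Theorem 0.1]{OS}, we may assume that we are in one of two cases. In the first, $\Gamma=(\Z/2)^2$ acts on $H^0(\Omega^1_A)$ by three distinct characters, and $\rho(Y)=3$. In the second, $\Gamma$ is dihedral of order $8$, it acts by the sum of a character and the irreducible representation of dimension two, and $\rho(Y)=2$.

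\begin{proof}[Proof of Theorem \ref{thm:CY}\textup{(a)}]
These representations are defined over $\Q$. So the isotypic decomposition gives an isogeny $A'=\prod_jA_j\to A$, with factors of dimensions $(1,1,1)$ or $(1,2)$ that are preserved by the linear parts of $\Gamma$. Choose invariant polarizations $H_j$ on them. The space $\Lambda'=\bigotimes_j\Lambda_{H_j}$ consists of invariant algebraic classes. Its dimension is $8$ or $6$, which equals $2\rho(Y)+2$. Hence $\Lambda'=K_{\mathrm{num}}(Y)_\Q$.

The construction given for $\underline m$ in Section \ref{sec:fibers} applies to any isogeny, and identifies $\Stab_{\Lambda'}(A)$ with $\Stab_{\Lambda'}(A')$. By Theorem \ref{thm:main}, applied once for each factor, the latter space is $\Disc_{1,1,1}$ or $\Disc_{1,2}$ of a point. It thus consists of the polynomials in $\PPP_{1,1,1}$ or $\PPP_{1,2}$ together with a logarithm. This is the universal cover, since these spaces of polynomials retract by deformation onto the constants $\CC^*$.

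Each of these stability conditions is determined by its central charge and the phase of skyscraper sheaves. Hence it is $\Gamma$-invariant, and the inducing theorem applies.
\end{proof}

\subsection*{Type K and crepant resolutions}
Let $\Gamma$ act on $S\times E$. Every automorphism of $S\times E$ is a product of automorphisms of the factors \cite{Bea}, so $\Gamma$ acts on $S$ and on $E$. Let $\Lambda=N(S)^\Gamma_\Q$, with $v$ the $\Gamma$-average of the Mukai vector. We write $w^\Gamma$ for the average of $w$, and identify $\Lambda^\vee$ with $\Lambda_\CC$ by the Mukai pairing.

By \cite[Theorem 1.1]{Bri08}, a component $\Stab^\dagger(S)$ of $\Stab(S)$ is a covering space of $\QQQ(S)$. Fix an invariant ample class $\omega$ with $\omega^2>2$. The set $\QQQ^\Gamma=\QQQ(S)\cap\Lambda_\CC$ contains $e^{i\omega}$. It is connected, being the complement of a locally finite union of complex hyperplanes in a connected open subset of $\Lambda_\CC$. Let $\mathcal S\subset\Stab^\dagger(S)$ be the component of the preimage of $\QQQ^\Gamma$ that contains the standard geometric stability condition with central charge $e^{i\omega}$.

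\begin{Lem}\label{lem:K3}
The set $\mathcal S$ is a connected component of $\Stab_\Lambda(S)$, and its points are $\Gamma$-invariant.
\end{Lem}

\begin{proof}
It is open, since it is a covering space of $\QQQ^\Gamma$. Let $\sigma_j\in\mathcal S$, with central charges $\Omega_j$, converge in $\Stab_\Lambda(S)$ to a point with central charge $\Omega$.

Every non-zero $w\in N(S)$ with $w^2\ge-2$ is the Mukai vector of a $\sigma_j$-semistable object. This is \cite[Theorem 2.15]{BM2} for generic stability conditions, and the general case follows because semistability is closed. So there is a constant $C$, independent of $j$, with $\norm{w^\Gamma}\le C\abs{(\Omega_j,w)}$ for all such $w$. By density this holds for all $w\in\Sigma$, and it then holds for $\Omega$ too.

If $(\Omega,w)=0$ for some $w\in\Sigma$, then $w^\Gamma=0$. This forces $(\Omega_j,w)=0$, which is impossible. Hence $\Omega\in\QQQ^\Gamma$, and the covering property shows that the limit lies in $\mathcal S$. So $\mathcal S$ is closed. Finally, the standard stability condition with central charge $e^{i\omega}$ is invariant, and the invariant locus is a union of components.
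\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}\textup{(b)} and \textup{(c)}]
The discs of degree at most one in $\mathcal S$ form a connected component of $\Disc_1(S)$, since each of them can be shrunk to its center. The family $\Omega_0+\zeta\Omega_1$ stays in $\QQQ^\Gamma$ for all $\zeta\in\Delta$ exactly when $(\Omega_0,\Omega_1)\in\PPP(S,\Gamma)$. In that case it has a unique lift through each point of $\mathcal S$ over $\Omega_0$. So our component is the pull-back of the covering $\mathcal S\to\QQQ^\Gamma$ to $\PPP(S,\Gamma)$.

By Theorem \ref{thm:main}, it is a component of $\Stab_{\Lambda,H}(S\times E)$. The group $\Gamma$ acts trivially on $\Lambda\otimes\Lambda_H$ and on $\mathcal S$. It therefore fixes the central charge and the restriction of each point of the component, and hence the point itself. The inducing theorem gives a component of the space of stability conditions on $[(S\times E)/\Gamma]$ with respect to $\Lambda\otimes\Lambda_H$.

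If the action is free, this stack is $Y$. Since $S$ has no odd cohomology, we have $K_{\mathrm{num}}(Y)_\Q=K_{\mathrm{num}}(S\times E)^\Gamma_\Q=\Lambda\otimes\Lambda_H$, which proves (b). For (c), transport the component along the equivalence $\Db(Y)\cong\Db([(S\times E)/\Gamma])$ of \cite{BKR}.
\end{proof}

\begin{Ex}\label{ex:Kummer}
Let $S$ be the Kummer surface of $E_1\times E_2$. Let $\Gamma=\Z/2$ act on $S$ by the involution induced by $(-1,1)$, and on $E_3$ by $-1$. Then $Y$ is a crepant resolution of $(E_1\times E_2\times E_3)/(\Z/2)^2$, one of the Kummer threefolds listed in \cite[Section 10]{BMS}. The invariant part of $H^2(S,\Z)$ has rank $18$: rationally, it is spanned by the two fiber classes and the sixteen exceptional curves. So $N(S)^\Gamma$ has rank $20$, and the component of Theorem \ref{thm:CY}(c) has dimension $40$.
\end{Ex}

\begin{thebibliography}{LMPSZ}

\bibitem[Bea]{Bea} A.~Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in: Classification of algebraic and analytic manifolds, Progr. Math. 39, Birkh\"auser, 1983, 1--26.

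\bibitem[BKR]{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem[BM1]{BM1} A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014), 707--752.

\bibitem[BM2]{BM2} A.~Bayer and E.~Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014), 505--590.

\bibitem[BMS]{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016), 869--933. Numbering as in arXiv:1410.1585.

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007), 317--345.

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008), 241--291.

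\bibitem[Dut]{Dut} U.~Dutta, \emph{Stability conditions on Calabi--Yau threefolds of type K}, arXiv:2610.38298.

\bibitem[DV]{DV} U.~Dutta and N.~Vilches, \emph{Contractibility of stability manifolds of surfaces fibered over curves of positive genus}, arXiv:2612.23461.

\bibitem[FLZ]{FLZ} L.~Fu, C.~Li and X.~Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022), 5669--5690.

\bibitem[Hai]{Hai} F.~Haiden, \emph{An extension of the Siegel space of complex abelian varieties and conjectures on stability structures}, Manuscripta Math. 163 (2020), 87--111.

\bibitem[HS]{HS} F.~Haiden and B.~Sung, \emph{The stability manifold of $E\times E\times E$}, arXiv:2410.08028.

\bibitem[Hyp]{Hyp} \emph{Homotopy realization of hyperplane arrangements in stability manifolds of projective varieties}, arXiv:2612.26741.

\bibitem[Ike]{Ike} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021), 136--157.

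\bibitem[Li25]{Li25} C.~Li, \emph{A real reduction of the manifold of Bridgeland stability conditions}, arXiv:2506.21995.

\bibitem[Li26]{Li26} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[Liu]{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021), 135--157.

\bibitem[LLL+]{Fam} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LMPSZ]{LMPSZ} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem[MMS]{MMS} E.~Macr\`i, S.~Mehrotra and P.~Stellari, \emph{Inducing stability conditions}, J. Algebraic Geom. 18 (2009), 605--649.

\bibitem[Muk]{Muk} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981), 153--175.

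\bibitem[OS]{OS} K.~Oguiso and J.~Sakurai, \emph{Calabi--Yau threefolds of quotient type}, Asian J. Math. 5 (2001), 43--77.

\bibitem[OY]{OY} G.~Ouchi and T.~Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

\bibitem[Pol]{Pol} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007), 109--134.

\bibitem[RS]{RS} Q.~I.~Rahman and G.~Schmeisser, \emph{Analytic theory of polynomials}, Oxford University Press, 2002.

\end{thebibliography}

\end{document}
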